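\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\EMD}{EMD}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}

\title{Streaming Earth Mover's Distance:\\ Every Constant Factor Requires Almost Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Earth Mover's Distance (EMD), the minimum cost of a perfect matching between $n$ red and $n$ blue points, is one of the original benchmark problems for geometric streams. In high dimension, the known small-space algorithms lose a polylogarithmic factor. Other problems fare much better. For minimum spanning tree, facility location and diameter, any polynomial space budget $n^{\delta}$ suffices for a constant factor, and for Max-Cut, Chen, Jiang and Krauthgamer [STOC 2023] reach $1+\varepsilon$ in polylogarithmic space.

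We prove that EMD has no algorithm of either kind. For every fixed $\delta>0$, an algorithm with $n^{1-\delta}$ bits of space cannot approximate Euclidean EMD in dimension $\log n$ within any constant factor, or even within $(\log\log n)^{1/12}$. This holds for insertion-only streams and for every fixed number of passes. We also show that a constant-factor sketch for EMD over $\{0,1\}^d$ needs $2^{(1-o(1))d}$ bits, which is almost the size of the full histogram. The bound of Andoni, Indyk and Krauthgamer [SODA 2008] was $\Omega(d)$.

The proof places in the hypercube many copies of one of two graphs, which have identical local statistics but very different matching costs. To show that a short protocol detects only local statistics, we bound the high-order differences of its acceptance probability, by induction on the number of messages.
\end{abstract}

\section{Introduction}
\label{sec:intro}

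Earth Mover's Distance (EMD), also called the Wasserstein-1 distance, is a standard way to compare two point sets, with uses from image retrieval to statistics. Its streaming complexity has been studied ever since Indyk~\cite{Ind04} introduced geometric streams, where the points come from a grid $[\Delta]^d$. A randomly-shifted quadtree gives an $O(d\log\Delta)$-approximation in space $\poly(d\log\Delta)$~\cite{Cha02,Ind04}. In high dimension this ratio was improved in~\cite{AIK08}, and then to $\tilde O(\log n)$, with two passes, in~\cite{CJLW22}. In the plane, more space buys a constant ratio, namely $O(1/\delta)$ with roughly $\Delta^{\delta}$ bits~\cite{ABIW09}.

In high dimension, no constant ratio is known even with space $n^{0.99}$. Yet the best lower bound we are aware of for large constant ratios is only logarithmic in $n$~\cite{AIK08}. We close this gap by proving an almost linear lower bound.

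Formally, for multisets $A,B\subset\mathbb{R}^d$ of $n$ points each and a fixed $p\ge1$, let
\[
  \EMD(A,B):=\min_{\text{bijection }\sigma:A\to B}\ \sum_{x\in A}\|x-\sigma(x)\|_p .
\]
The stream presents the points of $A$ (red) and $B$ (blue) in arbitrary order. An algorithm is an \emph{$\alpha$-approximation} if, with probability at least $2/3$, it reports a value between $\EMD(A,B)$ and $\alpha\cdot\EMD(A,B)$.

The broader question is whether the quadtree's distortion must appear in the approximation ratio. Chen, Jiang and Krauthgamer~\cite{CJK23} single out constant-factor approximation in high dimension as a central challenge of the area. For Max-Cut they show that the distortion can be paid for in space instead, which yields ratio $1+\varepsilon$ with $\poly(\varepsilon^{-1}d\log\Delta)$ bits. Other benchmark problems allow a similar exchange at a polynomial price. Space $n^{\delta}$ suffices for ratio $\tilde O(\delta^{-2})$ for minimum spanning tree~\cite{CCJLW23}, $O(\delta^{-1})$ for facility location~\cite{CFJ22}, and $O(\delta^{-1/2})$ for diameter~\cite{Ind03,KPSW25}. Together with the planar result, this suggests that high-dimensional EMD should have such a tradeoff too.

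\subsection{Our Results}

It does not. However large a constant ratio we allow, the exponent of the space complexity stays at~$1$.

\begin{theorem}[Streaming EMD in $\ell_p$ Norm]
\label{thm:stream}
Fix $\delta>0$, $1\le p<\infty$ and a number of passes, and let $n$ be sufficiently large. Every randomized streaming algorithm that computes a $(\log\log n)^{1/(6p)}$-approximation to EMD in $\ell_p$ uses at least $n^{1-\delta}$ bits of space. This holds even for insertion-only streams of $2n$ distinct points in $[\Delta]^d$, with $d\le\log n$ and $\Delta=n^3+1$.
\end{theorem}

Storing the input takes $O(n\log^2n)$ bits, so for every constant ratio and constant number of passes the space complexity is $n^{1\pm o(1)}$. For comparison, two passes and polylogarithmic space give a constant ratio for facility location~\cite{CFJ22}, and a constant number of passes with space $n^\delta$ give ratio $1+\varepsilon$ for minimum spanning tree~\cite{CCJLW23}.

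\paragraph{Sketching and Data Reduction}
Theorem~\ref{thm:stream} follows from a two-party bound, in which Alice holds $A$ and Bob holds $B$.

\begin{theorem}[Communication for EMD over the Hypercube]
\label{thm:comm}
Fix $\delta>0$, $1\le p<\infty$ and an integer $r\ge1$. Let $d$ be sufficiently large and $n\ge2^{(1+\delta)d}$. Every public-coin protocol with $r$ messages that computes a $(\log d)^{1/(5p)}$-approximation to the EMD in $\ell_p$ of two $n$-point multisets in $\{0,1\}^d$ communicates at least $2^{(1-\delta)d}$ bits.
\end{theorem}

Alice can send her entire histogram in $O(2^d\log n)$ bits, so this bound is almost tight as well. The bound of Andoni, Indyk and Krauthgamer~\cite{AIK08}, for ratio $\alpha$ in $\ell_1$ and any number of messages, is $\Omega(d/\alpha)$. The case $r=1$ of Theorem~\ref{thm:comm} covers all sketches, linear or not. In particular it covers data reduction in the style of~\cite{CJK23}, where $A$ is replaced by a small weighted sample.

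Two questions remain open. The best ratio achievable in space $n^{1-\delta}$ lies between $(\log\log n)^{\Omega(1)}$ and $\tilde O(\log n)$, and we do not determine it. Our proof also does not extend to, say, $\log n$ passes.

\subsection{Technical Overview}

Using locality-sensitive hashing, an algorithm with space $n^{1-\delta}$ can recover all the input points in a large ball around a sampled point. With luck it recovers a few related balls at once, and each further pass lets it enlarge them. We construct inputs on which such information says nothing about EMD, and then prove that no protocol learns more.

\paragraph{Graphs That Agree Locally}
We start from two graphs with red and blue vertices. In $G_\yes$, almost every vertex is matched to a neighbor of the opposite color. In $G_\no$, apart from a few exceptional vertices, the two colors lie in different connected components. Nevertheless, the two graphs have exactly the same multiset of radius-$R$ balls. The exceptional vertices are hubs of high degree. They come in $R$ layers, and each layer delays by one step the moment at which a local observer can tell a true partner from a hub. This phenomenon goes back to Kuhn, Moscibroda and Wattenhofer~\cite{KMW16}, and our construction adapts the degree padding of Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos~\cite{KMNT20} so that it preserves the separation of the colors.

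\paragraph{Placing a Graph in the Hypercube}
We want edges to become short and everything else to look random. Assigning a sparse random vector to each edge does not define an embedding, because these vectors do not sum to zero around cycles. We therefore map each vertex to an entire coset of a subspace that contains all the cycle sums. This is a randomized form of the $\ZZ_2$-homology cover, which Arzhantseva, Guentner and \v{S}pakula~\cite{AGS12} used in the study of coarse embeddings. We call the result a \emph{gadget}.

Distant points of a gadget are still weakly correlated, and a second-moment sketch could detect this. Following Khot and Naor~\cite{KN06}, we work modulo a small code with large dual distance, which makes these correlations negligible. The difference $B-A$ consists of almost $n$ independent gadgets, all of the same kind, plus a little noise. Its EMD is small for $G_\yes$ and large for $G_\no$.

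\paragraph{High-Order Differences}
Since there are almost $n$ gadgets, we must show that switching one of them changes the acceptance probability by $o(1/n)$. We view this probability as a function of the set of gadget points that are present, and expand it in finite differences. Terms that involve few clusters of points cancel between $G_\yes$ and $G_\no$. The other terms can be grouped so that each group is a $k$-th order difference at $k$ almost independent locations. For a single message of $s$ bits, the noise lets us write such a difference as a level-$k$ Fourier coefficient, which is typically about $(s/n)^{k/2}$. A large constant $k$ then suffices for $s=n^{1-\delta}$.

\paragraph{From One Message to Many}
A later message can aim at gadget points that were discovered earlier, so its Fourier coefficients need not be typical at the locations we care about. We handle this by applying the same expansion to the earlier messages. By induction, what the speaker knows is a signed combination of distributions that each depend on a few clusters only. Given those clusters, most of a much longer and more spread-out list of points is still uniformly random. Each message thus costs a constant factor in $k$ and in $R$.

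\subsection{Related Work}

Polynomial lower bounds for large constant ratios are known for diameter in dynamic streams, in general metrics~\cite{KPSW25} and in Euclidean space~\cite{PSW26,GH26}. Their exponents necessarily tend to zero as the ratio grows, and deletions are essential to them. For minimum spanning tree and facility location, one-pass $\Omega(\sqrt n)$ bounds are known for ratios below $1.10$ and $1.085$, respectively~\cite{CCJLW23,CFJ22}. On the algorithmic side, the Max-Cut algorithm of~\cite{CJK23} was extended in~\cite{MW25} to give oracle access to the cut.

For EMD, most lower bounds concern embeddings into $L_1$, over the hypercube~\cite{KN06} or the plane~\cite{NS07,GO26}. By~\cite{AKR18}, bounds of this kind rule out sketches of constant size and constant ratio. Our use of a level-$k$ inequality follows the analysis of Boolean Hidden Matching~\cite{GKK08} and Hypermatching~\cite{VY11}, although we do not reduce from these problems.

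\section{Preliminaries}
\label{sec:prelim}

Logarithms are in base $2$, and we identify $\{0,1\}^d$ with $\FF^d$ and a multiset with its vector of multiplicities. For an integer vector $\omega$ indexed by $\FF^d$, let $\|\omega\|_{\EMD}$ be the EMD between its positive and negative parts, after the entry at the origin is adjusted so that the entries sum to zero. By Kantorovich duality this is a seminorm and $\EMD(A,B)=\|B-A\|_{\EMD}$. Clearly $\|\omega\|_{\EMD}\le d^{1/p}\|\omega\|_1$.

In a protocol, the parties alternate, each message has a prescribed length, and the receiver of the last message gives the output. The \emph{cost} is the total length of the messages.

The Fourier coefficients of a random element $x$ of a finite $\FF$-vector space $\Omega$ are the numbers $\E(-1)^{\xi(x)}$, for linear maps $\xi:\Omega\to\FF$. If all coefficients of two distributions agree up to $2\varepsilon$, then by Fourier inversion their total variation (TV) distance is at most $\varepsilon|\Omega|$.

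\paragraph{Parameters}
Throughout, $\delta\in(0,1/10)$, $r$ and $p$ are fixed and $d$ is sufficiently large. Define the constants
\[
 k_0:=1,\quad k_t:=\Big\lceil\frac{k_{t-1}+6}{\delta}\Big\rceil,\quad K_t:=k_1+\dots+k_t,\quad K:=K_r,\quad \gamma:=\frac1{8K},\quad \theta:=\frac{\gamma^2}{16},
\]
and note that $\gamma\le\delta$. The remaining parameters depend on $d$:
\begin{gather*}
 \eta:=(\log d)^{-1/4},\qquad L:=\Big\lceil\frac{K+2}{\eta\theta}\Big\rceil,\qquad \lambda:=2^{-2\gamma d},\qquad q:=2^{\lceil2\delta d\rceil},\\
 \rho_0:=0,\qquad \rho_t:=2K(2\rho_{t-1}+2L+1),\qquad R:=\rho_{r+1}=O(1/\eta).
\end{gather*}

\paragraph{Sites}
The binary entropy of $\theta$ is at most $2\sqrt\theta=\gamma/2$, so a Hamming ball of radius $\theta d$ has at most $2^{\gamma d/2}$ points. Let $C\subseteq\FF^d$ be the span of $\lfloor\gamma d\rfloor$ random vectors. By a union bound, with positive probability every nonzero vector of $C^\perp$ has weight above $\theta d$. Fix such a $C$ and let $U:=\FF^d/C$. We call the elements of $U$ \emph{sites}. Note that $2^{(1-\gamma)d}\le|U|\le2^d$.

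An \emph{$\eta$-sparse vector} $y\in\FF^d$ has independent coordinates that equal $1$ with probability $\eta$. We also regard $y$ as a site. For a linear map $\xi:U\to\FF$ put $\beta(\xi):=\E(-1)^{\xi(y)}$. Such maps are given by the vectors of $C^\perp$, so for $\xi\ne0$,
\begin{equation}
\label{eq:bias}
 0\le\beta(\xi)\le\beta:=2^{-2\eta\theta d},\qquad\text{and}\qquad \beta^L\le|U|^{-2K-4}.
\end{equation}

We need the following version of the standard level-$k$ inequality.

\begin{lemma}[Level-$k$ Inequality]
\label{lem:levelk}
Let $Z_{i,u}$, for $i\in[k]$ and $u\in U$, be independent random variables with mean zero and $|Z_{i,u}|\le1/\lambda$. Let $s\ge1$, and let $\psi$ be a random variable on the same space with $0\le\psi\le2^{2s}$ and $\E\psi=1$. For $\bar u\in U^k$ put $h_{\bar u}:=\E[\psi\prod_iZ_{i,u_i}]$. Then $|h_{\bar u}|\le\lambda^{-k}$ and $\sum_{\bar u}h_{\bar u}^2\le4(2s/\lambda^2)^k$.
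\end{lemma}

\begin{proof}
The first bound is immediate. Consider the multilinear polynomial $Q(Z):=\sum_{\bar u}h_{\bar u}\prod_iZ_{i,u_i}$. Given $Z$, draw independent signs $\sigma_{i,u}$ with means $\lambda Z_{i,u}$. Unconditionally these are independent uniform signs, and $Q(Z)=\lambda^{-k}\E[Q(\sigma)\mid Z]$. Bonami's inequality~\cite[Theorem~9.21]{OD14} states that $\|Q(\sigma)\|_w\le(w-1)^{k/2}\|Q(\sigma)\|_2$ for $w\ge2$ and $Q$ of degree $k$. Take $w=2s$ and let $w'$ be its conjugate exponent. Then $\|\psi\|_{w'}\le\|\psi\|_\infty^{1/w}\le2$, and by the inequalities of H\"older and Jensen,
\[
 \sum_{\bar u}h_{\bar u}^2=\E[\psi\,Q(Z)]\le2\|Q(Z)\|_w\le2\lambda^{-k}(2s)^{k/2}\Big(\sum_{\bar u}h_{\bar u}^2\Big)^{1/2}.\qedhere
\]
\end{proof}

\section{Two Gadgets That Agree Locally}
\label{sec:gadgets}

In this section we define the two gadgets and establish, in Theorem~\ref{thm:gadget}, the properties that make them hard to tell apart. All graphs have their vertices colored red or blue, and isomorphisms preserve the colors. A \emph{ball} is an induced subgraph, rooted at its center.

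\begin{lemma}[Locally Identical Graphs]
\label{lem:graphs}
There are graphs $G_\yes$ and $G_\no$ of girth greater than $2R+1$, with $\exp(O(R^3\log(R/\eta)))$ vertices, that have the same multiset of radius-$R$ balls up to isomorphism. Each has a set of \emph{core} vertices, half red and half blue, that forms at least a $1-\eta$ fraction of its vertices, such that:
\begin{itemize}
\item the core of $G_\yes$ has a perfect matching of red--blue edges; and
\item no connected component of $G_\no$ contains core vertices of both colors.
\end{itemize}
\end{lemma}

In particular, the two graphs have the same number of vertices and of edges. Let $G=(V,E)$ be either of them. We identify edge sets with vectors in $\FF^E$, and write $\partial z\in\FF^V$ for the set of vertices that have odd degree in $z$.

\begin{definition}[Gadget]
The \emph{tokens} of $G$ are the elements of $P:=V\times\FF^E$. A token $a=(v,z)$ has $\sgn(a):=1$ if $v$ is blue and $\sgn(a):=-1$ if $v$ is red. Draw independently a uniform site $x_v$ for every $v\in V$ and an $\eta$-sparse vector $y_e$ for every $e\in E$, and extend $x$ and $y$ linearly to $\FF^V$ and $\FF^E$. The \emph{placement} $\varphi:P\to U$ is
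\[
 \varphi(v,z):=x(\one_v+\partial z)+y(z).
\]
For $S\subseteq P$ let $\mu_S:=\sum_{a\in S}\sgn(a)\one_{\varphi(a)}\in\ZZ^U$. The \emph{gadget} of $G$ is the random vector $\mu_P$.
\end{definition}

Each $\varphi(a)$ is uniform, because $\one_v+\partial z$ has odd weight. Since $R=O((\log d)^{1/4})$, the graphs have $d^{o(1)}$ vertices and edges, and the number of tokens is
\[
 m:=|P|=2^{o(d)} .
\]

\paragraph{Tokens Determined by Other Tokens}
Let $\bar a=(a_1,\dots,a_j)$ be a tuple of tokens, with $a_i=(v_i,z_i)$. For $I\subseteq[j]$ write $v_I:=\sum_{i\in I}\one_{v_i}$ and $z_I:=\sum_{i\in I}z_i$, with sums over $\FF$. Let $G[\bar a,\rho]$ be the subgraph induced on the vertices within distance $\rho$ of $\{v_1,\dots,v_j\}$, and let $E_\rho(\bar a)$ be its edge set.

\begin{definition}[Closure]
The \emph{closure} $\cl_\rho(\bar a)$ consists of the tokens $(v,z)$ for which there is $I\subseteq[j]$ such that $f:=z+z_I$ satisfies $f\subseteq E_\rho(\bar a)$ and $\partial f=\one_v+v_I$. The tuple $\bar a$ is \emph{$\rho$-spread} if $a_i\notin\cl_\rho(a_1,\dots,a_{i-1})$ for all $i$.
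\end{definition}

The closure contains the entries of $\bar a$, grows when $\bar a$ is extended, and is empty for the empty tuple. For $(v,z)$, $I$ and $f$ as in the definition,
\begin{equation}
\label{eq:closure}
 \varphi(v,z)=\sum_{i\in I}\varphi(a_i)+y(f).
\end{equation}
Thus the placement of $\cl_\rho(\bar a)$ is determined by $\varphi(\bar a)$ and the vectors $y_e$ for $e\in E_\rho(\bar a)$.

\begin{theorem}
\label{thm:gadget}
The placements have the following two properties.
\begin{enumerate}
\item \emph{(Independence)} Let $1\le t\le r$. In either graph, let $\bar b$ be a tuple of fewer than $k_{t-1}$ tokens and let $\bar a$ be a $\rho_t$-spread tuple of $k_t$ tokens. There is a set $J\subseteq[k_t]$ with $|J|\ge k_t-k_{t-1}$ such that, up to TV distance $|U|^{-3}$, the vector $(\varphi(a_i))_{i\in J}$ is uniform in $U^J$ and independent of the placement of $\cl_{\rho_{t-1}}(\bar b)$.
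\item \emph{(Agreement)} For $j\le K$ there is a bijection $\bar a\mapsto\bar a'$ from $j$-tuples of tokens of $G_\yes$ to $j$-tuples of tokens of $G_\no$ with the following property. For every $\bar a$ there is a sign-preserving bijection $\cl_{\rho_r}(\bar a)\to\cl_{\rho_r}(\bar a')$ that, for all $i$, maps $a_i$ to $a'_i$ and $\cl_{\rho_r}(a_1,\dots,a_i)$ onto $\cl_{\rho_r}(a'_1,\dots,a'_i)$. Under this bijection the placements of the two closures are within TV distance $|U|^{-3}$.
\end{enumerate}
\end{theorem}

\subsection{Constructing the Graphs (Proof of Lemma~\ref{lem:graphs})}

The \emph{$0$-signature} of a vertex is its color. Its \emph{$(i+1)$-signature} is its color together with the multiset of $i$-signatures of its neighbors; this determines its own $i$-signature. Two graphs are \emph{$i$-equivalent} if they have the same multiset of $i$-signatures. We first build an $R$-equivalent pair and then raise its girth. Let $M:=\lceil R/\eta\rceil$.

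\paragraph{The First Pair}
The yes-graph consists of $M^2$ disjoint red--blue edges, whose endpoints form the core, and a complete bipartite graph between $M$ red and $M$ blue vertices. The no-graph consists of $M$ stars with a blue center and $M$ red leaves each, and $M$ stars with the colors exchanged; its core is the set of leaves. These graphs are $1$-equivalent and have the two itemized properties. Their maximum degree is $M$, and less than a $1/M$ fraction of the vertices lies outside the core.

\paragraph{Adding a Layer of Hubs}
Suppose we have an $i$-equivalent pair, $i\ge1$, of maximum degree at most $D$. Let $D':=2DM$ and transform each graph as follows. Take $D'$ disjoint copies of it. For every original vertex $v$ and color $\kappa$, add $D-\deg_\kappa(v)$ \emph{hubs} of color $\kappa$, where $\deg_\kappa(v)$ counts the neighbors of $v$ of that color. Join each of these hubs to all $D'$ copies of $v$. The new core consists of the copies of core vertices.

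We claim that for every $j\ge0$, the $(j+1)$-signature of a copy of $v$, and that of a hub of $v$ of a given color, are functions of the old $j$-signature of $v$, with the same functions in both graphs. For each $j$, the claim for hubs follows from the claim for copies, because all neighbors of a hub are copies of $v$. For copies, the case $j=0$ holds because every copy has exactly $D$ neighbors of each color. For $j\ge1$, the old $j$-signature of $v$ gives the $(j-1)$-signatures of $v$ and of its neighbors, as well as the number of hubs of $v$ of each color. By induction, this determines the new $j$-signatures of all neighbors of a copy of $v$, which proves the claim.

Since $i\ge1$, the $i$-signature of $v$ also determines how many hubs of each color it receives. Hence the new pair is $(i+1)$-equivalent. The core matching is inherited by the copies. Mapping the copies and hubs of $v$ back to $v$ takes connected sets to connected sets, so the two colors of the no-graph's core remain separated. The maximum degree is now at most $D'$, and the fraction of core vertices drops by at most $2D/D'=1/M$.

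After $R-1$ steps we have an $R$-equivalent pair whose core has density at least $1-R/M\ge1-\eta$. Its degrees are at most $(2M)^R$, so it has $(2M)^{O(R^2)}$ vertices.

\paragraph{Raising the Girth}
Let $e_0$ be the common number of edges. We use the groups of Margulis~\cite{Mar82}. By Sanov's theorem, the matrices $g=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $g'=\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ generate a free group, hence so do $g_i:=g^ig'g^{-i}$ for $i\in[e_0]$. A nonempty reduced word of length at most $2R+1$ in the $g_i$ is a non-identity matrix with entries of magnitude $e_0^{O(R)}$. It therefore remains a non-identity element of $\Gamma:=\mathrm{SL}_2(\ZZ/Q\ZZ)$ for a suitable $Q=e_0^{O(R)}$.

In each graph, number and orient the edges. Pass to the cover on $V\times\Gamma$ in which the $i$-th edge $(v,v')$ gives the edges $\{(v,h),(v',hg_i)\}$ for all $h\in\Gamma$. A cycle of the cover spells a reduced word that is trivial in $\Gamma$, so the girth exceeds $2R+1$. Signatures, the density of the core and the two itemized properties all lift to the cover, and its size is as claimed.

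Finally, every radius-$R$ ball is now a tree, and it is determined by the $R$-signature of its center. Indeed, going down from the center, the signatures of the children of a vertex are those of its neighbors, with one copy of its parent's signature removed. \qed

\subsection{Proof of Theorem~\ref{thm:gadget}}

We use two combinatorial facts. The second is a counting form of Hanf locality (see~\cite{FSV95}).

\begin{fact}
\label{fact:near}
Let $f\subseteq E$ be such that $\partial f$ contains at most one vertex other than the vertices $v_1,\dots,v_j$ of $\bar a$. If $f\not\subseteq E_{\rho+L}(\bar a)$, then $f$ has more than $L$ edges outside $E_\rho(\bar a)$.
\end{fact}

\begin{proof}
Suppose $f$ has at most $L$ edges outside $E_\rho(\bar a)$. If a component of $f$ contains a cycle, then the cycle has more than $L$ edges, and one of them lies in $E_\rho(\bar a)$. Otherwise the component has two leaves, and one of them is some $v_i$. So every component meets $G[\bar a,\rho]$, and all its vertices are within $L$ further steps of that subgraph.
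\end{proof}

The \emph{$\rho$-type} of a tuple of vertices is the isomorphism class of the subgraph induced on the vertices within distance $\rho$ of it, with the entries of the tuple labeled.

\begin{fact}
\label{fact:hanf}
If $j(2\rho+1)\le R$, then $G_\yes$ and $G_\no$ have equally many $j$-tuples of vertices of each $\rho$-type.
\end{fact}

\begin{proof}
We use induction on the number of components of the type. A connected type lies inside the radius-$R$ ball around the first entry, so its count is determined by the multiset of these balls. Now let a type have $c\ge2$ components. The product of their counts is the number of tuples whose corresponding sub-tuples have these $c$ connected types. Whether a tuple is counted depends only on its type, and a counted tuple has either the given type or a type with fewer than $c$ components. Subtracting the latter proves the fact.
\end{proof}

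\paragraph{Fourier Coefficients of the Placement}
Fix a tuple $\bar a$ of length $j$, an edge set $E^*$, and linear maps $\xi_1,\dots,\xi_j:U\to\FF$. For a site $u$ let $I(u):=\{i:\xi_i(u)=1\}$. By the definition of $\varphi$,
\[
 \sum_i\xi_i(\varphi(a_i))=\sum_{v\in V}\zeta_v(x_v)+\sum_{e\in E}\zeta_e(y_e),
\]
where $\zeta_v(u)$ is the $v$-coordinate of $v_{I(u)}+\partial z_{I(u)}$ and $\zeta_e(u)$ is the $e$-coordinate of $z_{I(u)}$. Both are linear in $u$. Conditioned on $(y_e)_{e\in E^*}$, the Fourier coefficient of $\varphi(\bar a)$ at $(\xi_1,\dots,\xi_j)$ is therefore
\begin{equation}
\label{eq:fourier}
 \one\big[\partial z_{I(u)}=v_{I(u)}\text{ for all }u\big]\cdot\prod_{e\in E^*}(-1)^{\zeta_e(y_e)}\cdot\prod_{e\notin E^*}\beta(\zeta_e).
\end{equation}
By~\eqref{eq:bias}, its magnitude is at most $\beta^L$ whenever some $z_{I(u)}$ has more than $L$ edges outside $E^*$.

\paragraph{Independence}
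Let $\rho:=\rho_{t-1}$, and let $J$ be the set of indices $i$ with $a_i\notin\cl_{\rho+L}(\bar b,a_1,\dots,a_{i-1})$. We first bound $|J|$. Call a set $I$ of positions in the concatenated tuple $(\bar b,\bar a)$ a \emph{relation} if $z_I\subseteq E_{\rho+L}(\bar b,\bar a)$ and $\partial z_I=v_I$. Relations are closed under symmetric difference, and every $i\notin J$ gives a relation whose last position is that of $a_i$.

Suppose the number of indices outside $J$ exceeds the length of $\bar b$. Then some nontrivial combination of their relations avoids all positions of $\bar b$. This relation $I$ is nonempty, since the last positions are distinct; let $a_i$ be its last entry. The tuple $(\bar b,\bar a)$ has at most $2K$ entries, so every component of $G[(\bar b,\bar a),\rho+L]$ has diameter below $2K(2\rho+2L+1)=\rho_t\le R$, and by the girth bound it is a tree. Hence every component of $z_I$ is a tree of diameter below $\rho_t$. It has at least two leaves, all in $\{v_1,\dots,v_i\}$, so one leaf is in $\{v_1,\dots,v_{i-1}\}$. Thus $z_I\subseteq E_{\rho_t}(a_1,\dots,a_{i-1})$, and $a_i\in\cl_{\rho_t}(a_1,\dots,a_{i-1})$. This contradicts that $\bar a$ is spread, so $|J|\ge k_t-k_{t-1}$.

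Now fix $i\in J$ and put $\bar c:=(\bar b,a_1,\dots,a_{i-1})$. Apply~\eqref{eq:fourier} to the tuple $(\bar c,a_i)$ with $E^*:=E_\rho(\bar c)$. Suppose the last linear map is nonzero, and choose $u$ where it equals $1$. Either $\partial z_{I(u)}\ne v_{I(u)}$, and the coefficient vanishes, or else $z_{I(u)}\not\subseteq E_{\rho+L}(\bar c)$ because $i\in J$. In the second case the coefficient has magnitude at most $\beta^L$ by Fact~\ref{fact:near}. So up to TV distance $|U|^{2K}\beta^L\le|U|^{-4}$, the site $\varphi(a_i)$ is uniform and independent of the pair $(\varphi(\bar c),(y_e)_{e\in E^*})$. This pair determines the earlier sites $\varphi(a_1),\dots,\varphi(a_{i-1})$ and, by~\eqref{eq:closure}, the placement of $\cl_\rho(\bar b)$. Adding the errors over $i\in J$ proves the first property.

\paragraph{Agreement}
Let $\rho:=\rho_r$. By Fact~\ref{fact:hanf}, there is a bijection $\bar v\mapsto\bar v'$ between the $j$-tuples of vertices of the two graphs that preserves $(\rho+L)$-types. For each $\bar v$ fix an isomorphism $\iota$ that witnesses this, and extend its action on edges arbitrarily to a bijection between the two full edge sets. Map the tuple $\bar a=((v_i,z_i))_i$ to $\bar a':=((v'_i,\iota z_i))_i$. This is a bijection on tuples of tokens.

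On subsets of $E_{\rho+L}(\bar a)$, the map $\iota$ commutes with $\partial$. Therefore $(v,z)\mapsto(\iota v,\iota z)$ is a sign-preserving bijection between the closures of $\bar a$ and $\bar a'$, and between those of their prefixes. It takes a witness $(I,f)$ to the witness $(I,\iota f)$. By~\eqref{eq:closure}, it remains to compare $\varphi(\bar a)$ and $\varphi(\bar a')$ when conditioned on the same values $y_e=y_{\iota e}$ for $e\in E^*:=E_\rho(\bar a)$.

Call $(\xi_1,\dots,\xi_j)$ \emph{local} if for every $u$ we have $z_{I(u)}\subseteq E_{\rho+L}(\bar a)$ and $\partial z_{I(u)}=v_{I(u)}$. It is local for $\bar a$ exactly when it is local for $\bar a'$, and in that case~\eqref{eq:fourier} has the same value in both graphs. Otherwise both values have magnitude at most $\beta^L$, by Fact~\ref{fact:near}. The TV distance is thus at most $|U|^{K}\beta^L\le|U|^{-3}$. \qed

\section{Communication and Streaming Lower Bounds}
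\label{sec:lb}

We hide a vector $\mu\in\ZZ^U$ as the noisy difference of two uniformly random inputs. Let $\nu$ be the distribution on $\ZZ_q$ that gives the residue $j\in(-q/2,q/2]$ probability proportional to $\lambda^{|j|}$. It is symmetric, and $\nu(j\pm1)\le\nu(j)/\lambda$ for all $j\in\ZZ_q$. A \emph{noise layer} is a vector in $\ZZ_q^U$ with independent entries drawn from $\nu$.

\begin{definition}[Shift Experiment]
In the \emph{$t$-th shift experiment} on $\mu$, Alice receives a uniform $X\in\ZZ_q^U$ and Bob receives $Y=X+\mu+N_1+\dots+N_{K_t}\bmod q$, where the $N_i$ are independent noise layers (and $K_0=0$).
\end{definition}

From now on $s:=|U|^{1-\delta}$. Both main theorems follow from the next lemma, which we prove in Sections~\ref{sec:one} and~\ref{sec:diff}.

\begin{lemma}[One Gadget Is Undetectable]
\label{lem:one}
Run a protocol with $r$ messages and cost at most $s$ in the $r$-th shift experiment. Its acceptance probabilities when $\mu$ is the gadget of $G_\yes$ and when $\mu$ is the gadget of $G_\no$ differ by at most $|U|^{-2}$.
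\end{lemma}

\subsection{The Reduction to EMD (Proof of Theorems~\ref{thm:stream} and~\ref{thm:comm})}

We prove Theorem~\ref{thm:comm} with $3\delta$ in place of $\delta$. We may assume that Alice speaks first, by increasing $r$ by one. Since $s/2\ge2^{(1-3\delta)d}$, it suffices to rule out a protocol for EMD of cost at most $s/2$.

Let $T:=\lfloor2^{-\gamma d}|U|/m\rfloor$, and consider the $r$-th shift experiment where $\mu$ is the sum of $T$ independent gadgets. In the yes case they all come from $G_\yes$, and in the no case from $G_\no$. Switch the gadgets one at a time. In each step we may fix the public coins and the other $T-1$ gadgets, and let Bob add the latter to his input. By Lemma~\ref{lem:one}, no protocol with $r$ messages and cost $s$ distinguishes the two cases with advantage more than $T|U|^{-2}=o(1)$. We now use the EMD protocol to obtain a constant advantage.

\paragraph{From Residues to Multisets}
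Let $\omega:=\mu+N_1+\dots+N_K\in\ZZ^U$, with the noise entries taken in $(-q/2,q/2]$, and let $j:=\lceil2/\gamma\rceil$. A given site receives tokens from $j$ or more gadgets with probability at most $(Tm/|U|)^j\le2^{-2d}$. A given noise entry has magnitude at least $j$ with probability $O(\lambda^j)$. So with probability $1-o(1)$ we have $\|\omega\|_\infty\le j(m+K)\le H:=dm$.

Identify $\ZZ_q$ with $\{0,\dots,q-1\}$. Alice attaches to her first message the list of sites $u$ with $X_u<H$ or $X_u\ge q-H$, together with the values $X_u$. The expected length of this list is $O(dH|U|/q)=o(s)$ bits, so with probability $1-o(1)$ it fits into $s/2$ bits. Bob can now compute $X+\omega$ over the integers. At an unlisted site it equals $Y_u$, and at a listed site he knows $X_u$ and recovers $\omega_u$ from $Y_u-X_u \bmod q$, as $q>2H$. If one of these likely events fails, the parties act arbitrarily.

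For every site $u$, Alice puts into $A$ exactly $H+X_u$ copies of each point of the coset $u\subseteq\FF^d$, and Bob puts into $B$ exactly $H+X_u+\omega_u$ copies. Each has at most $2q2^d\le n$ points, and pads up to $n$ with copies of the origin. Then $\EMD(A,B)$ is the seminorm of $\omega$, viewed as a vector on $\FF^d$ that is constant on cosets.

\paragraph{The Gap}
Let $\Xi:=Tm|C|d^{1/p}$. There are at most $\eta Tm$ tokens whose vertex is outside the core. The noise has expected $\ell_1$ norm $O(\lambda|U|)=o(\eta Tm)$. So with probability $1-o(1)$, the value $\EMD(A,B)$ is within $2\eta\Xi$ of the EMD between the cosets of the red core tokens and those of the blue core tokens.

In the yes case, for each edge $e=\{v,v'\}$ of the core matching, pair the token $(v,z)$ with $(v',z+\one_e)$. Their sites differ by $y_e$, so translation by $y_e$ matches the two cosets at expected cost at most $|C|(\eta d)^{1/p}$. By Markov's inequality, with probability at least $0.99-o(1)$,
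\[
 \EMD(A,B)\le100\,\eta^{1/p}\,\Xi .
\]

In the no case, the difference between the sites of a red core token $(v,z)$ and a blue core token $(v',z')$ is uniform in $U$. For tokens of different gadgets this holds by independence. Within one gadget it holds because $v$ and $v'$ lie in different components, so that $\one_v+\one_{v'}+\partial(z+z')\ne0$. Hence the coset of a given red core token is within Hamming distance $\theta d$ of some blue core coset with probability at most $Tm2^{\gamma d/2}/|U|=o(1)$. With probability $1-o(1)$, at least $Tm/3$ red core tokens are thus farther than $\theta d$ from all blue core tokens, and
\[
 \EMD(A,B)\ge\big(\theta^{1/p}/3-2\eta\big)\,\Xi\ge\theta\,\Xi/4 .
\]

The ratio of the two bounds is $\Omega((\log d)^{1/(4p)})$, which exceeds $(\log d)^{1/(5p)}$. Comparing the estimate with $\theta\Xi/4$ therefore gives the right answer with probability at least $0.65$ in each case, at total cost at most $s$. This contradiction proves Theorem~\ref{thm:comm}. \qed

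\paragraph{Concluding Theorem~\ref{thm:stream}}
Given $n$, let $d:=\lfloor(\log n)/(1+\delta)\rfloor$. Replace the $i$-th point $x\in\{0,1\}^d$ of Alice by $(n^3x+\one,\,i)$, and the $i$-th point $x$ of Bob by $(n^3x+\one,\,n+i)$. These are distinct points of $[n^3+1]^{d+1}$, and their EMD divided by $n^3$ lies between $\EMD(A,B)$ and $\EMD(A,B)+2/n$. Since $\EMD(A,B)$ is either $0$ or at least $1$, an $\alpha$-approximation for the new points, with $\alpha<n/2$, gives a $2\alpha$-approximation for the old ones. For $\alpha=(\log\log n)^{1/(6p)}$ we have $2\alpha\le(\log d)^{1/(5p)}$.

The parties simulate $k$ passes of a streaming algorithm by exchanging its memory $2k-1$ times. By Theorem~\ref{thm:comm}, the memory has $\Omega(2^{(1-\delta)d})=\Omega(n^{1-2\delta})$ bits. Rescaling $\delta$ completes the proof. \qed

\subsection{Switching One Gadget (Proof of Lemma~\ref{lem:one})}
\label{sec:one}

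Let $\Phi$ be a function from subsets of $P$ to a real vector space. For a tuple $\bar a$ of $j$ distinct tokens and a set $S$ disjoint from it, define the \emph{difference}
\[
 \nabla_{\bar a}\Phi(S):=\sum_{I\subseteq[j]}(-1)^{j-|I|}\,\Phi\big(S\cup\{a_i:i\in I\}\big).
\]
It does not depend on the order of the entries, so we also use sets as subscripts.

\begin{lemma}[Expansion along Spread Tuples]
\label{lem:expand}
Fix $0\le t\le r$, a linear order on $P$ and a set $S\subseteq P$. Then
\[
 \Phi(S)=\sum_{\bar a}\nabla_{\bar a}\Phi(S_{\bar a}),
\]
where $\bar a$ ranges over the increasing $\rho_t$-spread tuples of at most $k_t$ tokens of $S$, including the empty tuple. Here $S_{\bar a}$ consists of those tokens $b\in S$ outside $\bar a$ for which, if exactly $i$ entries of $\bar a$ precede $b$, either $i=k_t$ or $b\in\cl_{\rho_t}(a_1,\dots,a_i)$.
\end{lemma}

\begin{proof}
By inclusion--exclusion, $\Phi(S)=\sum_{Q\subseteq S}\nabla_Q\Phi(\emptyset)$. Scan a set $Q$ in increasing order, and select a token if it lies outside the closure of those selected so far, stopping after $k_t$ selections. The outcome is $\bar a$ exactly when $\bar a\subseteq Q\subseteq\bar a\cup S_{\bar a}$. The terms of these sets $Q$ sum to $\nabla_{\bar a}\Phi(S_{\bar a})$.
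\end{proof}

We call a term \emph{long} if its tuple has $k_t$ entries, and \emph{short} otherwise. There are at most $m^{k_t}$ terms of each kind. A short term is a signed sum of at most $2^{k_t}$ values of $\Phi$, all at subsets of $\cl_{\rho_t}(\bar a)$.

The long terms are controlled by the next lemma. The \emph{view} of a protocol consists of the transcript, together with the input and private coins of the receiver of the last message. If there are no messages, either party may be designated as the receiver.

\begin{lemma}[High-Order Differences Are Small]
\label{lem:diff}
Let $0\le t\le r$, and consider a private-coin protocol with $t$ messages and cost at most $s$. Let $F(\mu)$ be the distribution of its view in the $t$-th shift experiment on $\mu$. Take either graph, with arbitrary signs on its tokens, and put $\Phi(S):=F(\mu_S)$. Then for every $\rho_t$-spread tuple $\bar a$ of $k_t$ tokens and every set $S$ disjoint from it,
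\[
 \E_\varphi\big\|\nabla_{\bar a}\Phi(S)\big\|_1\le\tau_t:=\lambda^{-2K_t}|U|^{-3}.
\]
\end{lemma}

To deduce Lemma~\ref{lem:one}, fix the public coins and let $\Psi(S)$ be the acceptance probability on $\mu_S$. In each graph, expand $\Psi(P)$ by Lemma~\ref{lem:expand} with $t=r$ and a uniformly random order, and take expectations over the order and over $\varphi$. Acceptance is a function of the view, so by Lemma~\ref{lem:diff} every long term has expected magnitude at most $\tau_r$.

The expected contribution of a short tuple $\bar a$ depends only on the following data: the signed set $\cl_{\rho_r}(\bar a)$, the entries of $\bar a$ and the closures of its prefixes inside this set, and the distribution of the placement of this set. Indeed, these data tell whether $\bar a$ is spread, and the order induced on the closure is uniformly random. By the agreement property of Theorem~\ref{thm:gadget}, the contributions of $\bar a$ and $\bar a'$ differ by at most $2^K|U|^{-3}$. Since $m=2^{o(d)}$, the two acceptance probabilities differ by at most
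\[
 2m^K\tau_r+(2m)^K|U|^{-3}\le\lambda^{-3K}|U|^{-3}=2^{3d/4}|U|^{-3}\le|U|^{-2}.
\]
This proves Lemma~\ref{lem:one}. \qed

\subsection{Induction on the Messages (Proof of Lemma~\ref{lem:diff})}
\label{sec:diff}

Each party's input is uniform regardless of $\mu$. So for $t=0$ the function $F$ is constant and all its differences vanish. Let $t\ge1$, and write $k:=k_t$ and $k':=k_{t-1}$. We may assume that Bob sends the last message. Indeed, the noise is symmetric, so exchanging the parties only replaces $\mu$ by $-\mu$, and the lemma allows arbitrary signs.

\paragraph{Splitting the Noise}
Write Bob's input as $Y=W+N'_1+\dots+N'_k$, where $N'_1,\dots,N'_k$ are the last $k$ layers and
\[
 W:=X+\mu+N_1+\dots+N_{K_{t-1}} .
\]
Let $F'(\mu)$ be the joint distribution of $W$ and the full transcript $\pi$, and put $\Phi'(S):=F'(\mu_S)$.

Consider the protocol for the $(t-1)$-th shift experiment in which Bob receives $W$, adds the last $k$ layers himself using private coins, and the parties exchange the first $t-1$ messages. Bob is its last receiver, and his view determines the last message too. So $(\pi,W)$ is a fixed function of that view. Applying a fixed function cannot increase the $\ell_1$ norm of a signed measure, hence the induction hypothesis gives
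\begin{equation}
\label{eq:ih}
 \E_\varphi\big\|\nabla_{\bar b}\Phi'(S')\big\|_1\le\tau_{t-1}
\end{equation}
for every $\rho_{t-1}$-spread tuple $\bar b$ of $k'$ tokens and every $S'$ disjoint from it.

\paragraph{Moving the Differences onto the Noise}
For a transcript $\pi$, let $\chi_\pi(X,c)\in\{0,1\}$ indicate whether Alice, with input $X$ and coins $c$, is consistent with $\pi$. Let $g_\pi(Y)$ be the probability over Bob's coins that he is consistent with $\pi$ on input $Y$, and put $\bar g_\pi(W):=\E[g_\pi(W+N'_1+\dots+N'_k)]$, with the expectation over the $N'_i$. Then
\begin{equation}
\label{eq:rect}
 F(\mu)(\pi,X,c)=\Pr[X,c]\cdot\chi_\pi(X,c)\cdot\E_{N_1,\dots,N_{K_{t-1}}}\big[\bar g_\pi(W)\big].
\end{equation}
We discard transcripts with $g_\pi\equiv0$. For the others $\bar g_\pi>0$ everywhere, as $\nu$ has full support.

Adding $\sgn(a_i)\one_u$ to $W$ has the same effect on $\bar g_\pi$ as shifting the entry $N'_i(u)$. This multiplies the density of that entry by $1+Z_{i,u}$, where
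\[
 Z_{i,u}:=\frac{\nu\big(N'_i(u)-\sgn(a_i)\big)}{\nu\big(N'_i(u)\big)}-1 .
\]
The variables $Z_{i,u}$ are independent, have mean zero, and satisfy $|Z_{i,u}|\le1/\lambda$. For $\bar u\in U^k$, the $k$-th order difference of $\bar g_\pi$ at $W$ in the directions $\sgn(a_i)\one_{u_i}$ is therefore $\bar g_\pi(W)\,h_{\bar u}(\pi,W)$, where
\[
 h_{\bar u}(\pi,W):=\E_{N'_1,\dots,N'_k}\Big[\psi\prod_{i=1}^kZ_{i,u_i}\Big],\qquad \psi:=\frac{g_\pi(W+N'_1+\dots+N'_k)}{\bar g_\pi(W)} .
\]
Each difference acts on its own layer, so this also holds when $\bar u$ has repeated entries. Take this difference in~\eqref{eq:rect} and move the absolute value inside the expectation. The resulting weights are exactly the probabilities of the pairs $(\pi,W)$, so
\begin{equation}
\label{eq:key}
 \big\|\nabla_{\bar a}\Phi(S)\big\|_1\le\E_{(\pi,W)\sim\Phi'(S)}\big|h_{\varphi(\bar a)}(\pi,W)\big| .
\end{equation}

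We always have $|h_{\bar u}|\le\lambda^{-k}$. Call $(\pi,W)$ \emph{typical} if $\bar g_\pi(W)\ge2^{-2s}$. Given $W$, a transcript $\pi$ occurs with probability at most $\bar g_\pi(W)$, and there are at most $2^s$ transcripts. So for every $\mu$, the atypical pairs have probability at most $2^{-s}$. Let $h^*_{\bar u}$ equal $|h_{\bar u}|$ on typical pairs and $0$ elsewhere. By Lemma~\ref{lem:levelk}, for every pair $(\pi,W)$,
\begin{equation}
\label{eq:level}
 \sum_{\bar u\in U^k}h^*_{\bar u}(\pi,W)^2\le4(2s/\lambda^2)^k .
\end{equation}

\paragraph{Expanding the Earlier Messages}
If $\varphi(\bar a)$ were uniform and independent of $\Phi'(S)$, then \eqref{eq:key} and~\eqref{eq:level} would finish the proof. To remove the dependence, expand $\Phi'(S)$ by Lemma~\ref{lem:expand}, with $t-1$ in place of $t$ and any fixed order. Writing $\langle\cdot,\cdot\rangle$ for the integral of a function against a signed measure, we obtain
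\[
 \E_\varphi\big\|\nabla_{\bar a}\Phi(S)\big\|_1\le\lambda^{-k}2^{-s}+\sum_{\bar b}\E_\varphi\big\langle h^*_{\varphi(\bar a)},\nabla_{\bar b}\Phi'(S_{\bar b})\big\rangle .
\]
By~\eqref{eq:ih}, each long term contributes at most $\lambda^{-k}\tau_{t-1}$.

A short term is at most a sum of $2^{k'}$ quantities $\E_\varphi\langle h^*_{\varphi(\bar a)},\Phi'(S')\rangle$ with $S'\subseteq\cl_{\rho_{t-1}}(\bar b)$. Here the distribution $\Phi'(S')$ depends only on the placement of that closure. Let $J$ be given by the independence property of Theorem~\ref{thm:gadget}. For $\bar w\in U^J$, let $h^J_{\bar w}$ be the pointwise maximum of $h^*_{\bar u}$ over all $\bar u\in U^k$ that extend $\bar w$. It takes values in $[0,\lambda^{-k}]$. By~\eqref{eq:level} and Cauchy--Schwarz, for every $(\pi,W)$ and uniform $\bar w$,
\[
 \E_{\bar w}h^J_{\bar w}(\pi,W)\le\Big(\frac{4(2s/\lambda^2)^k}{|U|^{k-k'}}\Big)^{1/2}=2^{1+k/2}\lambda^{-k}|U|^{(k'-\delta k)/2}\le2^{1+k/2}\lambda^{-k}|U|^{-3},
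\]
where we used $\delta k\ge k'+6$. Replacing $(\varphi(a_i))_{i\in J}$ by a uniform $\bar w$ that is independent of $\Phi'(S')$ changes the expectation by at most $\lambda^{-k}|U|^{-3}$. So each of these quantities is $O(\lambda^{-k}|U|^{-3})$.

There are at most $m^{k'}$ terms of each kind, and $2^{-s}\le|U|^{-3}\le\tau_{t-1}$. Since $m=2^{o(d)}$, we conclude that
\[
 \E_\varphi\big\|\nabla_{\bar a}\Phi(S)\big\|_1\le O(m^{k'})\cdot\lambda^{-k}\tau_{t-1}\le\lambda^{-2k}\tau_{t-1}=\tau_t .
\]
This completes the induction. \qed

\end{document}
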